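\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\eps{\varepsilon}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cH{{\mathcal H}}
\def\cM{{\mathcal M}}
\def\cT{{\mathcal T}}
\def\cD{{\mathcal D}}
\def\cK{{\mathcal K}}
\def\Re{\operatorname{Re}}
\def\tr{\operatorname{trace}}

\begin{document}

\title[Distribution solutions]
{Distribution solutions \\ of periodic nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every distribution solution of the cubic nonlinear Schr\"odinger equation on the
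circle is shown to be one of Bourgain's $L^2$ solutions; only local integrability
of the nonlinear term is assumed. The Cauchy problem therefore has exactly one
distribution solution if the datum is square integrable, and none otherwise.
Uniqueness is shown to fail for the cubic equation in dimensions $d\ge4$, for all
higher odd powers in dimensions $d\ge 2$, and for KdV on the circle. Each of these
has nonzero solutions with compact support in time and integrable nonlinear term.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Cauchy problem}
Let $\T=\R/2\pi\Z$, let $p\ge 3$ be an odd integer, and let $\omega=\pm1$. Consider
\begin{equation}\label{nls}
iu_t+\Delta u+\omega|u|^{p-1}u=0,\qquad x\in\T^d. \tag{NLS}
\end{equation}

\begin{definition}
A distribution solution on an open interval $I$ is a function which belongs to
$L^p(J\times\T^d)$ for every compact $J\subset I$, and satisfies \eqref{nls} in the
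sense of distributions on $I\times\T^d$.
\end{definition}

This is the largest class in which the nonlinear term has its ordinary meaning.
The spatial Fourier coefficients of such a solution are locally absolutely
continuous in $t$, and they define a distribution $u(t)$ for every $t\in I$.

Our principal concern is the case $d=1$, $p=3$. For each $u_0\in L^2(\T)$, Bourgain
\cite{B} constructed a solution in $C^0(\R,L^2)\cap L^4_{\rm loc}(\R\times\T)$ with
$u(0)=u_0$ and with constant $L^2$ norm. We call it the Bourgain solution.

To go beyond $L^2$, Christ \cite{C1} studied the modified equation
\begin{equation}\label{mod}
iu_t+u_{xx}+\omega\big(|u|^2-2\|u(t)\|_2^2\big)u=0, \tag{NLS$^*$}
\end{equation}
where, as everywhere below, Lebesgue norms on tori refer to normalized measure.
He solved it by a power series for data in $\cH^r=\{f:\widehat f\in\ell^r\}$,
$r<\infty$. The series is a solution in an \emph{extended sense}: whenever $T_\nu$ are
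Fourier multipliers whose symbols are finitely supported, are uniformly bounded, and
tend pointwise to $1$, the nonlinear term formed from $T_\nu u$ converges in the sense
of distributions, and the equation holds with this limit. That theory was carried
further in \cite{GH},\cite{OW}, and a construction for white noise data has recently
appeared \cite{D}.

\subsection{Motivations}
Three questions are suggested by \cite{C1}.

The first concerns uniqueness, which the power series does not provide. Guo, Kwon,
and Oh \cite{GKO} proved uniqueness in $C^0(I,H^{1/6})$, and Oh and Wang \cite{OW} in
$C^0(I,\cH^{3/2})$. Both spaces embed in $C^0(I,L^3)$, so neither contains the general
Bourgain solution. Is a Bourgain solution the only distribution solution with its
initial datum?

The second is whether it is really necessary to change the equation, and the meaning
of the word solution, outside $L^2$. Guo and Oh \cite{GO} showed that for data in
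$H^s\setminus L^2$, $-\tfrac18<s<0$, the unmodified equation has no solution in
$C^0(I,H^s)$ that is a limit of smooth solutions. Their theorem does not address
rougher data, or solutions of other origin.

The third concerns the nonuniqueness of solutions in the extended sense, proved in
\cite{C2} for $H^s$ with $s<0$ and for $\cH^r$ with $r>2$. Examples in better spaces
have since been given for generalized KdV equations \cite{GMPR}, again with a
generalized interpretation of the nonlinear term. For the Euler equations no such
interpretation is needed: Scheffer \cite{Sch} found nonzero solutions in $L^2_{t,x}$ with
compact support. Can this happen for a defocusing Schr\"odinger equation, or for KdV?
We know of no earlier example.

\subsection{Conclusions}
The main result answers the first two questions.

\begin{theorem}\label{thm:rigid}
Let $d=1$, $p=3$, and $\omega=\pm1$. Every distribution solution of \eqref{nls}, on any
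open interval, is the restriction of a Bourgain solution.
\end{theorem}

No bound on $\|u(t)\|_2$ is assumed. The norm of $L^3_{t,x}$ is invariant under the
scaling of the equation on the line. It thus lies at the level of $H^{-1/2}$, and of
the endpoint $\cH^\infty$ which is excluded in \cite{C1}.

\begin{corollary}\label{cor:cauchy}
Let $d=1$ and $p=3$, let $u_0$ be any distribution on $\T$, and let $T>0$. A
distribution solution of \eqref{nls} on $(0,T)$, with $u(t)\to u_0$ in the sense of
distributions as $t\downarrow0$, exists if and only if $u_0\in L^2$. It is then unique.
The same is true for \eqref{mod}.
\end{corollary}

The third question has an affirmative answer.

\begin{theorem}\label{thm:wild}
Let $\omega=\pm1$. Suppose that $p=3$ and $d\ge4$, or that $p\ge5$ and $d\ge2$. Let $I$ be
a bounded open interval, and let $v\in C^\infty(\overline I\times\T^d)$ satisfy \eqref{nls}
for $t$ near both endpoints. For every $\eps>0$ there exists a distribution solution
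$u\in L^p(I\times\T^d)$ which equals $v$ near both endpoints and satisfies
$\|u-v\|_{L^1(I\times\T^d)}<\eps$.
\end{theorem}

In particular, solutions with compact support in $I\times\T^d$ are dense in $L^1$, and
any two smooth functions on $\T^d$ can be joined by a solution in any prescribed time.
The energy-critical equations on $\T^3$ and $\T^4$ are included.

The KdV equation
\begin{equation}\label{kdv}
u_t+u_{xxx}+(u^2)_x=0,\qquad x\in\T, \tag{KdV}
\end{equation}
has much in common with the equation of Theorem~\ref{thm:rigid}. It is completely
integrable, and the space $L^2_{t,x}$ in which its nonlinear term is defined is scale
invariant. Uniqueness is known for solutions that are continuous in $L^2$; see
\cite{Zh} for the line and \cite{BIT} for the circle. Nevertheless:

\begin{theorem}\label{thm:kdv}
Let $I$ be a bounded open interval, and let $v\in C_c^\infty(I\times\T)$ be real, with
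spatial mean zero at each time. For every $\eps>0$ there exists a real
$u\in L^2(\R\times\T)$, vanishing for $t\notin I$, which satisfies \eqref{kdv} in the sense
of distributions on $\R\times\T$ and has $\|u-v\|_{L^1}<\eps$.
\end{theorem}

Finally, Theorem~\ref{thm:rigid} does not survive below $L^3$ if the extended sense is
adopted. This is a more routine matter, in the spirit of \cite{C2},\cite{GMPR}; we
include it because it shows the exponents in \cite{GKO},\cite{OW} to be optimal.

\begin{proposition}\label{prop:extended}
For $d=1$ and $p=3$, each of \eqref{nls}, \eqref{mod} has a nonzero solution in the
extended sense which has compact support in time and belongs to
$C^0(\R,H^s\cap\cH^r)$ for all $s<\tfrac16$ and $r>\tfrac32$.
\end{proposition}

We do not know whether distribution solutions of the defocusing equation are unique
when $p=3$ and $d\in\{2,3\}$, or when $p\ge5$ and $d=1$. The solutions in
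Theorems~\ref{thm:wild} and \ref{thm:kdv} are not asserted to be bounded in $L^2_x$.

\subsection{Method}
Write $\cL=i\partial_t+\Delta$, $S(t)=e^{it\Delta}$, and $\cN(u)=|u|^{p-1}u$.

The proof of Theorem~\ref{thm:rigid} rests on two linear estimates for functions with
$\cL u\in L^1$. The first says that if $u$ is bounded in $L^2_x$ then $u\in L^4_{t,x}$. It
comes from writing in physical space the first multilinear operator of \cite{C1},
which is also the first normal form of \cite{GKO}. The second compares the forward and
backward Duhamel formulas, and gives scale invariant information on $u(t)$ at every
time. This suffices to bound the transfer matrix of the Zakharov--Shabat system
\cite{ZS}, by a change of gauge performed one dyadic frequency at a time, as in Tao's
work on wave maps \cite{T}. The usual proof of conservation of mass involves quartic
integrals, but once the transfer matrix is bounded, conservation of its trace
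involves only cubic ones. The mass is then recovered from the trace. Related spectral
quantities are used in \cite{KVZ} to bound smooth solutions in rough norms.

Theorems~\ref{thm:wild} and \ref{thm:kdv} are proved by repeatedly replacing an error
by the self-interaction of an oscillatory wave, following
\cite{Sch},\cite{Shn},\cite{DS}. Concentration in time is exploited in
\cite{Shn},\cite{CL}, and resonant rectangles of frequencies in \cite{CKSTT}. The
difficulty here is that the force needed to switch the wave on and off must be small
in $L^1$. We use waves which are concentrated on small sets at two instants, by the
periodicity of the linear flow, but are spread out at most other times. For KdV this
force must also have a sign. That is arranged by means of integers modulo which there
are many cube roots of unity.

Throughout, $\varphi$ is a smooth even function with $0\le\varphi\le1$, equal to $1$ on
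$[-1,1]$ and supported in $[-2,2]$. The total variation of a measure on space-time is
denoted by $\|\cdot\|_\cM$, and $\delta_a$ is the Dirac mass at $t=a$, constant in $x$.
In \S\S\ref{sec:L4}--\ref{sec:mass} we take $d=1$ and $p=3$.

\section{A simple $L^4$ bound}\label{sec:L4}

\begin{proposition}\label{prop:L4}
Let $J$ be a bounded interval. Suppose that $u\in L^\infty(J,L^2)$ has norm $M$, and that
$F=\cL u\in L^1(J\times\T)$. Then
\[
\|u\|_{L^4(J\times\T)}^4\le C(1+|J|)M^4+CM^3\|F\|_{L^1(J\times\T)}.
\]
\end{proposition}

\begin{proof}
By taking Fej\'er means and using Fatou's lemma, we may suppose that $u$ is a
trigonometric polynomial in $x$ with absolutely continuous coefficients. Let $\sum^*$
denote summation over $j-k+l=n$ with $j\ne n\ne l$. For such indices
$n^2-j^2+k^2-l^2=2(n-j)(n-l)$. Define
\[
Q(f_1,f_2,f_3,f_4)={\sum}^*\,
\frac{\widehat f_1(j)\overline{\widehat f_2(k)}\widehat f_3(l)\overline{\widehat f_4(n)}}
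{2(n-j)(n-l)}.
\]
The sawtooth function $\sigma(a)=\sum_{m\ne0}m^{-1}e^{-ima}$ is bounded, and
\[
Q=\tfrac12\int_{\T^3}\sigma(a)\sigma(b)\,
f_1(x+a)\overline{f_2(x+a+b)}f_3(x+b)\overline{f_4(x)}\,da\,db\,dx.
\]
Fixing the argument of any one factor and applying Cauchy--Schwarz to the others gives
$|Q|\lesssim\|f_i\|_1\prod_{i'\ne i}\|f_{i'}\|_2$ for each $i$.

Since $\partial_t\widehat u(n)=-in^2\widehat u(n)-i\widehat F(n)$, it follows that
\[
\frac{d}{dt}Q(u,u,u,u)
=i{\sum}^*\,\widehat u(j)\overline{\widehat u(k)}\widehat u(l)\overline{\widehat u(n)}
+O\big(M^3\|F(t)\|_1\big).
\]
The sum equals $\|u\|_4^4-2\|u\|_2^4+\sum_n|\widehat u(n)|^4$. Integrate over $J$, and use
$|Q(u,u,u,u)|\lesssim M^4$.
\end{proof}

\begin{corollary}\label{cor:L4}
A distribution solution which belongs to $L^\infty(I,L^2)$ is the restriction of a
Bourgain solution.
\end{corollary}

\begin{proof}
By the proposition, $u\in L^4_{\rm loc}(I\times\T)$. Choose $t_0$ with $u(t_0)\in L^2$, and
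let $v$ be the Bourgain solution with $v(t_0)=u(t_0)$. On intervals $J\ni t_0$ of length
at most $1$, the operator $F\mapsto\int_{t_0}^tS(t-s)F(s)\,ds$ is uniformly bounded from
$L^{4/3}(J\times\T)$ to $L^4(J\times\T)$ \cite{B}. Hence, with norms taken on $J\times\T$,
\[
\|u-v\|_4\le C\big(\|u\|_4^2+\|v\|_4^2\big)\|u-v\|_4 .
\]
Thus $u=v$ on $J$ if $J$ is short. The same argument shows that the closed set
$\{t\in I:u(t)=v(t)\}$ is open.
\end{proof}

\section{A decomposition at fixed time}\label{sec:decomp}

Let $N$ range over $1,2,4,\dots$, and let $P_N$ have symbol $\varphi(n/N)-\varphi(2n/N)$.
We use two standard kernel bounds:
\begin{align}
&\|S(s)P_N\|_{L^1\to L^1}+\Big\|S(s)\sum_{N'\le N}P_{N'}\Big\|_{L^1\to L^1}\lesssim1
&&\text{if }|s|\le N^{-2},\label{near}\\
&\|S(s)P_N\|_{L^1\to L^\infty}+\|S(s)P_N^2\|_{L^1\to L^\infty}\lesssim|s|^{-1/2}
&&\text{if }|s|\le 4N^{-1}.\label{far}
\end{align}
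Both follow by periodizing the corresponding kernels on $\R$. In \eqref{near} the
symbols, after rescaling by $N$ and modification at $n=0$, form a bounded subset of
$C_c^\infty$. In \eqref{far} the kernels on $\R$ are $O(|s|^{-1/2})$ everywhere, and are
$O(|x|^{-2})$ for $|x|\ge32$ by integration by parts.

\begin{proposition}\label{prop:decomp}
Let $u$ be a function on $\R\times\T$ which is a trigonometric polynomial of bounded
degree in $x$, with absolutely continuous coefficients. Suppose that
$\|u\|_{L^3(\R,L^2)}+\|\cL u\|_{L^1}\le1$. Then for every $t$ there is a finite
decomposition $u(t)=g+\sum_Nr_N$, where $r_N$ has spectrum in $N/2\le|n|\le2N$, and
\begin{equation}\label{decomp}
\|g\|_1+\sum_NN^{-1}\big(\|r_N\|_\infty+\|r_N\|_2^2\big)\le C.
\end{equation}
The constant $C$ is absolute.
\end{proposition}

\begin{proof}
Take $t=0$ and write $F=\cL u$. For each $N$ and each sign choose $\tau_N^\pm$ with
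\[
N^{-1}\le\pm\tau_N^\pm\le2N^{-1},\qquad\|u(\tau_N^\pm)\|_2\le N^{1/3}.
\]
Duhamel's formula gives two representations $P_Nu(0)=e_N^\pm+g_N^\pm+d_N^\pm$, where
$e_N^\pm=S(-\tau_N^\pm)P_Nu(\tau_N^\pm)$ and
\[
g_N^\pm=i\int_0^{\pm N^{-2}}S(-s)P_NF(s)\,ds,\qquad
d_N^\pm=i\int_{\pm N^{-2}}^{\tau_N^\pm}S(-s)P_NF(s)\,ds.
\]
Set $g=\widehat u(0,0)+\sum_Ng_N^+$ and $r_N=e_N^++d_N^+$. We have
$|\widehat u(0,0)|\le\|u(\tau_1^+)\|_2+\|F\|_{L^1}\le2$. Summing over $N\le s^{-1/2}$ inside
the integral and applying \eqref{near} shows that $\|g\|_1\lesssim1$. Likewise
$\|g_N^\pm\|_1\lesssim1$.

Define
\[
c_N=N^{-1/6}+N^{-1}\int_{|s|\ge N^{-2}}|s|^{-1/2}\|F(s)\|_1\,ds.
\]
Then $\sum_Nc_N\lesssim1$, because $\sum_{N\ge|s|^{-1/2}}N^{-1}\le2|s|^{1/2}$. By Bernstein's
inequality and \eqref{far},
\[
\|e_N^\pm\|_\infty+\|e_N^\pm\|_2^2+\|d_N^\pm\|_\infty\lesssim Nc_N.
\]
It remains to show that $\|d_N^+\|_2^2\lesssim Nc_N$. Equating the two representations gives
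\begin{equation}\label{twosided}
\|d_N^+\|_2^2=\langle d_N^+,d_N^-\rangle+\langle d_N^+,g_N^--g_N^+\rangle
+\langle d_N^+,e_N^--e_N^+\rangle.
\end{equation}
The first term is, up to sign, the integral of $\langle S(s'-s)P_N^2F(s),F(s')\rangle$ over
a region where $s'<0$, $s\ge N^{-2}$, and $s-s'\le4N^{-1}$. Since $s-s'\ge s$ there,
\eqref{far} bounds it by $CNc_N$. The second term is
$O(\|d_N^+\|_\infty)=O(Nc_N)$. The third has modulus at most
$\tfrac12\|d_N^+\|_2^2+CNc_N$.
\end{proof}

\section{Transfer matrix bound}\label{sec:transfer}

\begin{lemma}\label{lemma:gauge}
Let $U=G+\sum_NR_N$ be a finite sum of $2\times2$ matrix functions on $\T$, where $R_N$ has
spectrum in $N/2\le|n|\le2N$. Suppose that
\[
\|R_N\|_\infty+\|R_N\|_2^2\le Nc_N,\qquad\|G\|_1+\sum_Nc_N\le A.
\]
Then the solution of $\Phi'=U\Phi$ with $\Phi(0)$ equal to the identity satisfies
$|\Phi|+|\Phi^{-1}|\le C(A)$ on $[0,2\pi]$.
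\end{lemma}

\begin{proof}
Constants may depend on $A$. Let $X_N$ be the primitive of $R_N$ with mean zero. Then
$\|X_N\|_\infty\lesssim c_N$ and $\|X_N\|_2\lesssim(c_N/N)^{1/2}$. Form the product
$\Gamma=\cdots e^{X_4}e^{X_2}e^{X_1}$, with the highest frequency on the left, and let
$\Gamma_N$ be the product of the factors with index greater than $N$. All these matrices
and their inverses are uniformly bounded, and $\Gamma_N^{\pm1}$ differs from the identity
pointwise by $O(\sum_{M>N}|X_M|)$. Now
\[
\Gamma'\Gamma^{-1}=\sum_N\Gamma_N\,(e^{X_N})'e^{-X_N}\,\Gamma_N^{-1},\qquad
(e^{X_N})'e^{-X_N}=R_N+O(|X_N|\,|R_N|).
\]
Consequently
\[
\Big\|\Gamma'\Gamma^{-1}-\sum_NR_N\Big\|_1
\lesssim\sum_{M\ge N}\|X_M\|_2\|R_N\|_2
\lesssim\sum_{M\ge N}(N/M)^{1/2}(c_Mc_N)^{1/2}\lesssim1.
\]
The matrix $\Gamma^{-1}\Phi$ solves a linear system whose coefficient,
$\Gamma^{-1}(U-\Gamma'\Gamma^{-1})\Gamma$, is therefore bounded in $L^1$. Gronwall's
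inequality bounds this matrix and its inverse.
\end{proof}

\section{Conservation of mass}\label{sec:mass}

For $f\in L^1(\T)$ and $\kappa>0$ put $q=f/\sqrt2$, $r=-\omega\bar q$, and
\[
U=\begin{pmatrix}\kappa&q\\ r&-\kappa\end{pmatrix}.
\]
Let $\Phi$ be as in Lemma~\ref{lemma:gauge}, and let $\cD(\kappa,f)=\tr\Phi(2\pi)$. This is a
continuous function of $f\in L^1$. In this section $dx$, $dy$ and $dy'$ denote ordinary
Lebesgue measure. The next lemma is a form of a classical trace formula.

\begin{lemma}\label{lemma:trace}
If $f\in L^2(\T)$ then
\[
\lim_{\kappa\to\infty}\kappa\big(e^{-2\pi\kappa}\cD(\kappa,f)-1\big)
=-\frac\omega4\int_0^{2\pi}|f|^2\,dx.
\]
\end{lemma}

\begin{proof}
Each column $(\alpha,\beta)$ of $e^{-\kappa x}\Phi$ satisfies $\alpha'=q\beta$ and
$\beta'=-2\kappa\beta+r\alpha$. Hence
\begin{align*}
\beta(x)&=e^{-2\kappa x}\beta(0)+\int_0^xe^{-2\kappa(x-y)}r(y)\alpha(y)\,dy,\\
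\alpha(x)&=\alpha(0)+\beta(0)\int_0^xq(y)e^{-2\kappa y}\,dy+B\alpha(x),
\end{align*}
where $B\alpha(x)=\iint_{0<y'<y<x}q(y)e^{-2\kappa(y-y')}r(y')\alpha(y')\,dy'\,dy$. By Young's
inequality $B$ has norm $O(\kappa^{-1})$ on $L^\infty[0,2\pi]$. For the first column we get
$\alpha(2\pi)=1+(B1)(2\pi)+O(\kappa^{-2})$, and
$2\kappa(B1)(2\pi)\to\int_0^{2\pi}qr\,dx$ because $2\kappa e^{-2\kappa y}1_{y>0}$ is an
approximate identity. For the second column,
$\|\alpha\|_\infty\lesssim\int_0^{2\pi}|q|e^{-2\kappa y}\,dy=o(\kappa^{-1/2})$, and so
$\beta(2\pi)=o(\kappa^{-1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $u$ be a distribution solution on $I$, and let $u_\nu$ be its Fej\'er means in $x$.
Fix $\kappa$ and a compact interval $J\subset I$. Since $u_\nu\to u$ in $L^3(J\times\T)$,
\begin{equation}\label{commutator}
E_\nu=\cL u_\nu+\omega\cN(u_\nu)=\omega\big(\cN(u_\nu)-\cN(u)_\nu\big)\to0
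\quad\text{in }L^1(J\times\T).
\end{equation}
Let $q,r,U,\Phi$ be associated to $f=u_\nu(t)$. Choose $\chi\in C_c^\infty(I)$ equal to $1$
on $J$. A fixed small multiple of $\chi u_\nu$ satisfies the hypotheses of
Proposition~\ref{prop:decomp} for all $\nu$. By Lemma~\ref{lemma:gauge}, $\Phi$ and
$\Phi^{-1}$ are therefore bounded on $J\times[0,2\pi]$, uniformly in $\nu$.

Introduce the second matrix of the Lax pair,
\[
V=i\begin{pmatrix}2\kappa^2-qr&q_x+2\kappa q\\ -r_x+2\kappa r&qr-2\kappa^2\end{pmatrix}.
\]
Direct calculation shows that $\Omega=U_t-V_x+UV-VU$ has zero diagonal. Its other entries
are $q_t-iq_{xx}+2iq^2r$ and $r_t+ir_{xx}-2iqr^2$, each of modulus $|E_\nu|/\sqrt2$. Moreover
\[
\partial_x\big(\Phi^{-1}(\Phi_t-V\Phi)\big)=\Phi^{-1}\Omega\Phi.
\]
Integrate over $[0,2\pi]$, multiply on the left by $\Phi(t,2\pi)$, and take the trace. The
terms involving $V$ cancel because $V$ is periodic, leaving
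\[
\frac d{dt}\cD(\kappa,u_\nu(t))
=\tr\Big(\Phi(t,2\pi)\int_0^{2\pi}\Phi^{-1}\Omega\Phi\,dx\Big)=O\big(\|E_\nu(t)\|_1\big).
\]
By \eqref{commutator}, $\cD(\kappa,u(t))$ takes the same value at all times $t\in J$ for
which $u(t)\in L^2$. These times have full measure. As $\kappa$ and $J$ are arbitrary,
Lemma~\ref{lemma:trace} shows that $\|u(t)\|_2$ is almost everywhere constant on $I$.
Corollary~\ref{cor:L4} now applies.
\end{proof}

\section{Waves that refocus}\label{sec:cell}

We turn to Theorem~\ref{thm:wild}. Let $k=2$ if $p=3$, and $k=1$ otherwise, so that
$2k\le d$. Put $s=p+\tfrac12$. Constants may depend on $p$ and $d$, but not on the large
integer $K$.

\begin{lemma}\label{lemma:comb}
There exists $\beta>2/p$ such that for each $K$ there is a solution $v$ of $\cL v=0$ on
$\R\times\T^k$, with spatial spectrum in $[(5p-2)K,(5p+2)K]^k$, satisfying
\[
\|v(0)\|_2=1,\qquad\|v(0)\|_1\lesssim K^{-\beta},\qquad
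\|v\|_{L^s([0,2\pi]\times\T^k)}\lesssim1.
\]
\end{lemma}

\begin{proof}
Let $D(t,y)=c\sum_n\varphi(n/K-5p)e^{iny-in^2t}$, with $c\sim K^{-1/2}$ chosen so that
$\|D(t)\|_2=1$. Then $\|D(0)\|_1\lesssim K^{-1/2}$. By Dirichlet's theorem we can write
$t/2\pi=a/q+\theta$ with $a,q$ coprime, $1\le q\le K$, and $|\theta|\le(qK)^{-1}$. Weyl's
inequality, in the form of \cite[Lemma 3.18]{B}, then states that
\[
\|D(t)\|_\infty\lesssim(K/q)^{1/2}(1+K^2|\theta|)^{-1/2};
\]
the shift of the spectrum by $5pK$ only translates $|D|$. Thus for $r>2$,
\begin{equation}\label{weyl}
\int_0^{2\pi}\|D(t)\|_\infty^r\,dt\lesssim K^{r/2-2}\sum_{q\le K}q^{1-r/2}
\lesssim\begin{cases}1&\text{if }r<4,\\K^{r/2-2}&\text{if }r>4.\end{cases}
\end{equation}
For $p=3,5$ take $v=\prod_{j=1}^kD(t,y_j)$ and $\beta=k/2$. The $L^s$ bound holds because
$\|v(t)\|_s^s\le\|D(t)\|_\infty^{k(s-2)}$ and $2<k(s-2)<4$.

For $p\ge7$ take $\beta=2/(s-2)$ and $J=\lceil K^{1-2\beta}\rceil$. Let
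$v=J^{-1/2}\sum_{j=1}^JD(t,y-y_j)$, where the $y_j$ are independent and uniformly
distributed on $\T$. Then $\|v(0)\|_1\lesssim(J/K)^{1/2}\lesssim K^{-\beta}$. For fixed
$(t,y)$ the summands have mean $0$ and variance $1$, so Rosenthal's inequality gives
$\mathbb E|v(t,y)|^s\lesssim1+J^{1-s/2}\|D(t)\|_s^s$. By \eqref{weyl} with $r=s-2$,
\[
\mathbb E\|v\|_{L^s}^s\lesssim1+(K/J)^{s/2-1}K^{-2}\lesssim1.
\]
Since $\mathbb E\|v(0)\|_2^2=1$ and $\|v(0)\|_2\lesssim\|v\|_{L^s}$, H\"older's inequality
bounds from below the probability that $\|v(0)\|_2\ge\tfrac12$. Hence some choice of the
$y_j$ has $\|v(0)\|_2\ge\tfrac12$ and $\|v\|_{L^s}\lesssim1$. Normalize it.
\end{proof}

The next lemma provides a wave $W$ which needs very little forcing, and whose nonlinear
term is equivalent, modulo a corrector $Z$, to a unit impulse.

\begin{lemma}\label{lemma:cell}
There exists $C_0$ with the following property. For each $\eta>0$ there are $T$ and
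$C_\eta$ such that for every $K$ there exist bounded functions $W,Z$ on $\R\times\T^d$,
supported in $0\le t\le T$ and with spatial spectra in $|\xi|\le C_0K$, for which
\begin{gather*}
\|W\|_{L^p}^p\le C_0,\qquad\|Z\|_{L^p}\le C_\eta,\\
\|\cL W\|_\cM\le C_\eta K^{-\beta},\qquad\|\cL Z+\cN(W)-\delta_0\|_\cM\le\eta.
\end{gather*}
\end{lemma}

\begin{proof}
\emph{A single burst.} The function $v$ of Lemma~\ref{lemma:comb} has period $2\pi$ in
$t$. By averaging, there is $t_0\in[0,2\pi]$ with
$\int_0^{2\pi}\|v(t)\|_s^s\|v(t-t_0)\|_s^s\,dt\lesssim1$. Put
\[
v_1=v(t,x_1,\dots,x_k),\qquad v_2=v(t-t_0,x_{k+1},\dots,x_{2k}),
\]
\[
W_0=1_{(2\pi,4\pi)}(t)\,(v_1+v_1v_2)+1_{(t_0,t_0+4\pi)}(t)\,v_2.
\]
Then $W_0$ is supported in $0\le t\le6\pi$, and $\|W_0\|_{L^s}\lesssim1$. Each of $v_1$,
$v_2$, $v_1v_2$ is annihilated by $\cL$, and each is cut off at times when its $L^1$ norm
is $O(K^{-\beta})$. Thus $\|\cL W_0\|_\cM\lesssim K^{-\beta}$.

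Let $\mu(t)$ be the spatial mean of $\cN(W_0)$. This nonlinear term is a sum of monomials
$v_1^a\bar v_1^{a'}v_2^b\bar v_2^{b'}$ with exponents less than $p$. By the location of
the spectrum of $v$, a monomial has mean zero unless $a=a'$ and $b=b'$. In that case its
mean is at least $1$, by H\"older's inequality. For $2\pi<t<4\pi$ the monomial
$v_1\cdot v_2\cdot\overline{v_1v_2}\cdot|v_1|^{p-3}$ is present. Therefore $\mu\ge0$ and
$m=\int\mu\,dt\ge1$.

Let $\Pi$ be the spatial multiplier with symbol $\prod_j\varphi(\xi_j/6p^2K)$. It is
selfadjoint, is uniformly bounded on $L^1$ and $L^\infty$, and fixes $\cN(W_0)$. For
$\Lambda\ge1$ let $G$ be $\Pi\big(\cN(W_0)1_{|W_0|\le\Lambda}\big)$ minus its spatial mean.
The $L^s$ bound gives
\begin{equation}\label{truncation}
\|G\|_{L^\infty}\lesssim\Lambda^p,\qquad
\|\cN(W_0)-\mu-\Pi G\|_{L^1}\lesssim\Lambda^{-1/2}.
\end{equation}

\emph{A succession of bursts.} Let $T=6\pi n$. For points $y_j\in\T^d$ to be chosen, set
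\begin{align*}
W&=(nm)^{-1/p}\sum_{j=0}^{n-1}W_0(t-6\pi j,x-y_j),\\
H&=(nm)^{-1}\sum_{j=0}^{n-1}G(t-6\pi j,x-y_j).
\end{align*}
The summands have disjoint supports in time. Hence $\|W\|_{L^p}\lesssim1$,
$\|\cL W\|_\cM\lesssim nK^{-\beta}$, and the spatial mean $\mu_W\ge0$ of $\cN(W)$ has
integral $1$.

To dispose of $H$, solve the damped equation
\begin{equation}\label{damped}
Y_t=i\Delta Y+iH-\Pi\big(|\Pi Y|^{p-2}\Pi Y\big),\qquad Y(0)=0.
\end{equation}
This is an ordinary differential equation in the space of trigonometric polynomials with
spectrum in $[-12p^2K,12p^2K]^d$. Its solution is global, since
\begin{equation}\label{energy}
\tfrac12\tfrac d{dt}\|Y\|_2^2+\|\Pi Y\|_p^p=\Re\langle iH,Y\rangle.
\end{equation}
Choose the $y_j$ successively, as follows. On $I_j=[6\pi j,6\pi(j+1)]$ let $Y^0$ solve the
equation without the term $iH$, with the same value as $Y$ at $6\pi j$. It does not
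depend on $y_j$. The map $z\mapsto|z|^{p-2}z$ is monotone, so
$\|Y-Y^0\|_2\le\int_{I_j}\|H\|_2\,dt\lesssim\Lambda^p/n$ on $I_j$. Since $G$ has spatial mean
zero, the average over $y_j$ of $\int_{I_j}\Re\langle iH,Y^0\rangle\,dt$ vanishes. Choose
$y_j$ so that this integral is nonpositive. The integral of \eqref{energy} over $I_j$ is
then at most $C\Lambda^{2p}/n^2$. Summing over $j$,
\begin{equation}\label{Ybound}
\|Y(T)\|_2^2+\int_0^T\|\Pi Y\|_p^p\,dt\lesssim\Lambda^{2p}/n.
\end{equation}

Define $Z=\Pi Y-i+i\int_0^t\mu_W$ for $0<t<T$, and $Z=0$ otherwise. Then
\begin{multline*}
\cL Z+\cN(W)-\delta_0=\big(\cN(W)-\mu_W-\Pi H\big)\\
-i1_{(0,T)}\Pi^2\big(|\Pi Y|^{p-2}\Pi Y\big)-i\Pi Y(T)\,\delta_T.
\end{multline*}
By \eqref{truncation}, \eqref{Ybound}, and H\"older's inequality, the total variation of
the right-hand side is at most a constant times
\[
\Lambda^{-1/2}+n^{1/p}(\Lambda^{2p}/n)^{(p-1)/p}+\Lambda^pn^{-1/2}.
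\]
Choose $\Lambda$, and then $n$, large in terms of $\eta$ alone. The bound for
$\|Z\|_{L^p}$ follows from \eqref{Ybound}.
\end{proof}

\section{Removal of the error}\label{sec:removal}

Write $\cP(u)=\cL u+\omega\cN(u)$.

\begin{lemma}\label{lemma:impulse}
Let $\rho\in C^0(\T^d)$ and $\eps>0$. There exists a bounded function $w$, supported in
$[0,\eps]\times\T^d$, such that
\[
\|w\|_{L^p}^p\le C_0\|\rho\|_1+\eps,\qquad\|\cP(w)-\rho\,\delta_0\|_\cM\le\eps.
\]
\end{lemma}

\begin{proof}
By uniform approximation we may suppose that $\rho=\omega b$, where $b=\cN(a)$ and $a$ is a
trigonometric polynomial. Fix $\eta>0$ and $\theta\in(2/(p\beta),1)$. Let $h\to0$ through
reciprocals of integers, put $K=\lfloor h^{-\theta}\rfloor$, and take $W,Z$ from
Lemma~\ref{lemma:cell}. Thus
\begin{equation}\label{window}
Kh\to0,\qquad h^{-2/p}K^{-\beta}\to0.
\end{equation}
For a function or measure $U$ let $U^h(t,x)=U(t/h^2,x/h)$, and define
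\[
\cT_aU(t,x)=\sum_\xi\widehat a(\xi)\,e^{i\xi\cdot x-i|\xi|^2t}\,U^h(t,x-2\xi t).
\]
Galilean invariance gives $\cL\cT_aU=h^{-2}\cT_a\cL U$. For $1\le r<\infty$,
\begin{equation}\label{transplant1}
\|\cT_aU\|_{L^r}\le\|\widehat a\|_{\ell^1}h^{2/r}\|U\|_{L^r},
\end{equation}
and the case $r=1$ extends to measures. If $U$ is supported in $0\le t\le T$ and has
spatial spectrum in $|\xi|\lesssim K$, then Bernstein's inequality gives
\begin{equation}\label{transplant2}
\|\cT_aU-aU^h\|_{L^r}\le C_{a,T}\,Kh\cdot h^{2/r}\|U\|_{L^r},
\end{equation}
because the spatial argument of $U$ is displaced by $O(h)$, while
$e^{-i|\xi|^2t}=1+O(h^2)$.

Set $w=h^{-2/p}\cT_aW+\omega\cT_bZ$, which is supported in $0\le t\le h^2T$. By these
estimates $\|w-h^{-2/p}aW^h\|_{L^p}\to0$. Since $a$ is nearly constant on cubes of side
$2\pi h$, it follows that $\limsup\|w\|_{L^p}^p\le C_0\|a\|_p^p=C_0\|\rho\|_1$. It follows also
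that $\cN(w)-h^{-2}b\,\cN(W)^h\to0$ in $L^1$. Applying \eqref{transplant2} to $\cN(W)$, we
obtain
\[
\cP(w)=h^{-2-2/p}\cT_a\cL W+\omega h^{-2}\cT_b\big(\cL Z+\cN(W)\big)+o(1)
\]
in total variation. The first term tends to zero by \eqref{window} and
\eqref{transplant1}. Since $h^{-2}\cT_b\delta_0=b\,\delta_0$, the second differs from
$\rho\,\delta_0$ by at most $\eta\|\widehat b\|_{\ell^1}$. Choose $\eta$ small, and then $h$.
\end{proof}

\begin{lemma}\label{lemma:step}
Let $I'\subset I$ be an open interval. Suppose that $u\in C^\infty(\overline I\times\T^d)$
and that $f=\cP(u)\in C_c^\infty(I'\times\T^d)$. For every $\eps>0$ there exists
$w\in C_c^\infty(I'\times\T^d)$ with
\[
\|w\|_{L^p}^p\le C\|f\|_{L^1}+\eps,\qquad\|w\|_{L^1}\le\eps,\qquad
\|\cP(u+w)\|_{L^1}\le\eps.
\]
\end{lemma}

\begin{proof}
Take a partition $t_0<t_1<\cdots$ of mesh $\theta$ of a compact subinterval of $I'$
containing the time support of $f$. Let $\rho_j=\int_{t_{j-1}}^{t_j}f\,dt$. Define
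$z=i\int_{t_{j-1}}^tf$ on $[t_{j-1},t_j)$, and $z=0$ elsewhere. Then
$iz_t=-f+\sum_j\rho_j\delta_{t_j}$, while $z$ and $\Delta z$ are uniformly $O(\theta)$. Hence
\[
\cP(u+z)=\sum_j\rho_j\delta_{t_j}+O(\theta).
\]
Fix $\theta$ small. Apply Lemma~\ref{lemma:impulse} to each $-\rho_j$, with tolerance
$\eps'$, translate the result to time $t_j$, and let $\tilde w$ be the sum. For small
$\eps'$ the summands have disjoint supports in $I'\times\T^d$. As $\eps'\to0$,
\[
\|\tilde w\|_{L^p}^p\le C_0\|f\|_{L^1}+o(1),\qquad
\Big\|\cP(\tilde w)+\sum_j\rho_j\delta_{t_j}\Big\|_\cM\to0.
\]
The measure of the support of $\tilde w$ tends to zero, so $\tilde w\to0$ in $L^{p-1}$.
Since $u+z$ is bounded, $\cN(u+z+\tilde w)-\cN(u+z)-\cN(\tilde w)\to0$ in $L^1$. Thus
$\|\cP(u+z+\tilde w)\|_\cM<\eps$ for suitable $\theta$ and $\eps'$.

Finally let $w=(z+\tilde w)*\psi$, where $\psi\ge0$ is a smooth approximate identity in
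space-time. As $\psi$ concentrates, $\cP(u+w)-\cP(u+z+\tilde w)*\psi\to0$ in $L^1$, and all
three conclusions follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
Choose $I'$ with compact closure in $I$, containing the time support of $\cP(v)$.
Starting from $u_0=v$, apply Lemma~\ref{lemma:step} with tolerances $4^{-j}\eps$ to obtain
$u_j=u_{j-1}+w_j$ for $j\ge1$. Then $\|w_j\|_{L^p}^p\lesssim4^{-j}\eps$ for $j\ge2$, so $u_j$
converges in $L^p$. Since $\cP(u_j)\to0$ in $L^1$, the limit $u$ is a distribution
solution. It equals $v$ for $t\notin I'$, and $\|u-v\|_{L^1}<\eps$.
\end{proof}

\section{The KdV equation}\label{sec:kdv}

A \emph{subsolution} is a pair $(u,R)$, consisting of a real $u\in L^2$ and a finite
measure $R\ge0$, both compactly supported in $I\times\T$, such that
\begin{equation}\label{subsolution}
u_t+u_{xxx}+(u^2+R)_x=0.
\end{equation}
The sign of $R$ matters, because $R$ is to be replaced by a square. For a real measure
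$E$, let $\|E\|_*$ be the infimum of $\mu(\R)$ over measures $\mu$ in the time variable
with $|E|\le\mu\otimes dx$. For functions this is the norm of $L^1_tL^\infty_x$. We use
two observations.

(a) Adding $\mu\otimes dx$ to $R$ does not affect \eqref{subsolution}. So if
\eqref{subsolution} holds with $R_1+E$ in place of $R$, where $R_1\ge0$, then it holds
with some $R\ge0$ satisfying $\|R\|_\cM\le\|R_1\|_\cM+2\|E\|_*$.

(b) If $(u,R)$ is a subsolution and $\psi\ge0$ is a smooth approximate identity with small
support, then
$\big(u*\psi,\ R*\psi+u^2*\psi-(u*\psi)^2\big)$ is a smooth subsolution, by Jensen's
inequality. As $\psi$ concentrates, the first component tends to $u$ in $L^2$, and the
mass of the second tends to $\|R\|_\cM$.

\begin{lemma}\label{lemma:kdv}
Let $0\le\rho\in C^\infty(\T)$ and $\eps>0$. There exist a bounded real function $w$ and
real measures $R_1\ge0$ and $E$, all supported in $[0,\eps]\times\T$, such that
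\begin{gather*}
w_t+w_{xxx}+(w^2+R_1+E-\rho\,\delta_0)_x=0,\\
\|w\|_{L^2}^2\le\|\rho\|_1+\eps,\qquad\|w\|_*+\|R_1\|_\cM+\|E\|_*\le\eps.
\end{gather*}
\end{lemma}

\begin{proof}
We take $w=Y_x$, where $Y$ has compact support in time and
\begin{equation}\label{potential}
Y_t+Y_{xxx}+Y_x^2+R_1+E=\rho\,\delta_0.
\end{equation}
The bound for $\|w\|_{L^2}$ will then follow from the others by integrating
\eqref{potential}. Four parameters are chosen, in this order: a small $\gamma>0$, and
large integers $q$, $M$, $\lambda$.

\emph{Positive forces with opposite effects.} Let $q$ be a product of $n$ distinct primes
congruent to $1$ modulo $3$. There are $3^n$ cube roots of $1$ modulo $q$, but only one
cube root of $0$. Put
\[
\cK=\{k\in\Z:|k-qM|<q,\ k^3\equiv1\bmod q\},\qquad c_k=1-|k-qM|/q,
\]
\[
V(\sigma,y)=\sum_{k\in\cK}c_k\cos(ky+k^3\sigma),\qquad B=\sum_{k\in\cK}c_k^2.
\]
The number $B$ is independent of $M$, and $B\ge3^n/4$. Let
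$F(y)=\sum_{|k|<q}(1-|k|/q)e^{iky}\ge0$ be the Fej\'er kernel, let $\sigma_j=2\pi j/q$, and set
\[
\nu^\pm=q^{-1}\sum_{j=0}^{q-1}F(y)\big(1\pm\cos(qMy+\sigma_j)\big)\,\delta(\sigma-\sigma_j).
\]
These measures are nonnegative and have mass at most $2$. Let $U^\pm$ solve
$U_\sigma+U_{yyy}=-\nu^\pm$ and vanish for $\sigma<0$. The average over $j$ of
$e^{i(l-k^3)\sigma_j}$ is $1$ if $k^3\equiv l\bmod q$, and is $0$ otherwise. Using this with
$l=0,1,-1$ in Duhamel's formula gives
\begin{equation}\label{opposite}
U^\pm=-1\mp V\qquad\text{for }\sigma>\sigma_{q-1}.
\end{equation}

\emph{Definition of $Y$.} Let $a=\big(6(\rho+\gamma)/(B\gamma)\big)^{1/2}$, and take $n$ so large
that $a\le\gamma$ everywhere. Put $\tau=2\pi\lambda^{-3}$, and let $T$ be a multiple of $\tau$
nearest to $\gamma/(3q^2M^2\lambda^2)$. For $\pm k\in\cK$ write
\[
a_k=a(x+3k^2\lambda^2t),\qquad\theta_k=k\lambda x+k^3\lambda^3t,\qquad c_{-k}=c_k.
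\]
Let $Y_1$ vanish outside $[0,T+\tau)$, and otherwise be given by
\[
Y_1=\begin{cases}
a(x)\,U^+(\lambda^3t,\lambda x),&0\le t<\tau,\\[2pt]
-\sum_{k\in\cK}c_ka_k\cos\theta_k,&\tau\le t<T,\\[2pt]
a(x+\gamma)\,(U^--V)(\lambda^3(t-T),\lambda x),&T\le t<T+\tau.
\end{cases}
\]
Thus a wave is emitted, travels a distance close to $\gamma$, and is absorbed. The forces
which accomplish this are
\[
R_1=\lambda^3a(x)\,\nu^+(\lambda^3t,\lambda x)
+\lambda^3a(x+\gamma)\,\nu^-(\lambda^3(t-T),\lambda x).
\]
We have $R_1\ge0$ and $\|R_1\|_\cM\le4\gamma$. Let
$\Theta=\tfrac12\lambda^2\sum_{k\in\cK}k^2c_k^2a_k^2$, and define $Y=Y_0+Y_1+Y_2$, where
\[
Y_0=1_{[0,T)}\Big(\rho-\int_0^t\Theta\Big),\qquad
Y_2=1_{[\tau,T)}\frac i{12\lambda}\sum_{k+l\ne0}\frac{c_kc_la_ka_l}{k+l}\,e^{i(\theta_k+\theta_l)}.
\]
Here and below $k,l$ range over $\cK\cup(-\cK)$ in double sums, so $Y_2$ is real. Define $E$
by \eqref{potential}.

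\emph{The absolutely continuous part of $E$.} Constants in bounds by powers of $\lambda$ may
depend on $\gamma,q,M$. The $x$ derivatives of $Y_0$ are $O(1)$, and
$\partial_xY_1=O(\lambda)$, $\partial_xY_2=O(1)$. In particular $\|w\|_*=O(\lambda^{-1})$. On the
first and third time intervals, which have length $O(\lambda^{-3})$, the density of $E$ is
$O(\lambda^2)$. On the second, $(\partial_t+\partial_x^3)Y_1=O(\lambda)$ and
\[
Y_x^2=\Theta-\tfrac14\lambda^2\sum_{k+l\ne0}kl\,c_kc_la_ka_l\,e^{i(\theta_k+\theta_l)}+O(\lambda).
\]
The term $\Theta$ is cancelled by $\partial_tY_0$. Since
\[
(\partial_t+\partial_x^3)e^{i(\theta_k+\theta_l)}=-3i\lambda^3kl(k+l)\,e^{i(\theta_k+\theta_l)},
\]
the sum is cancelled by $(\partial_t+\partial_x^3)Y_2$, up to $O(\lambda)$. As
$T=O(\lambda^{-2})$, the absolutely continuous part of $E$ has $\|\cdot\|_*$ norm
$O(\lambda^{-1})$.

\emph{The singular part of $E$.} This consists of the jumps of $Y$ not accounted for by
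$\rho\,\delta_0$ and $R_1$. Those of $Y_2$ are $O(\lambda^{-1})$. By \eqref{opposite}, those of
$Y_1$ at $\tau$ and $T+\tau$ are $a+O(\lambda^{-1})$ and $a(x+\gamma)$, respectively. There
remains the time $T$. Write $o(1)$ for quantities which become uniformly small when first
$M$ and then $\lambda$ is taken large. The set $\cK$ has fewer than $2q$ elements, and
$3k^2\lambda^2T=\gamma+o(1)$ for each of them. Since $T\in\tau\Z$, the remaining jump of $Y_1$
is therefore $o(1)$. Finally
\[
\int_0^T\Theta\,dt=\tfrac16\sum_{k\in\cK}c_k^2\int_0^{3k^2\lambda^2T}a(x+y)^2\,dy
=\frac1\gamma\int_0^\gamma\big(\rho(x+y)+\gamma\big)\,dy+o(1),
\]
so the jump of $Y_0$ at $T$ has modulus at most $(1+\|\rho'\|_\infty)\gamma+o(1)$. Altogether
$\|E\|_*\le(3+\|\rho'\|_\infty)\gamma+o(1)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kdv}]
We claim that for each smooth subsolution $(u,R)$ and each $\eps>0$ there is a smooth
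subsolution $(u',R')$ with
\[
\|u'-u\|_{L^2}^2\le2\|R\|_{L^1}+\eps,\qquad\|u'-u\|_{L^1}\le\eps,\qquad\|R'\|_{L^1}\le\eps.
\]
Take a partition of mesh $\theta$ as in Lemma~\ref{lemma:step}. Put
$\rho_j=\int_{t_{j-1}}^{t_j}R\,dt\ge0$, and $z=\int_{t_{j-1}}^tR_x$ on $[t_{j-1},t_j)$, with
$z=0$ elsewhere. Apply Lemma~\ref{lemma:kdv} to each $\rho_j$ at time $t_j$, with a
tolerance $\eps'$ so small that the supports are disjoint and lie in $I\times\T$. Let
$w,R_1,E$ be the sums of the resulting objects. Then $u+z+w$ satisfies
\eqref{subsolution} with $R$ replaced by
\[
R_1+E-(z_{xx}+2uz+z^2)-2(u+z)w.
\]
Both $z$ and the third term are uniformly $O(\theta)$. For fixed $\theta$, the quantities
$\|R_1\|_\cM$, $\|E\|_*$, and $\|w\|_*$ tend to zero with $\eps'$, while
$\|w\|_{L^2}^2\le\|R\|_{L^1}+o(1)$. The claim follows from (a) and (b).

Since $v$ has spatial mean zero, it is part of a smooth subsolution, with
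$R=\chi(t)-\partial_x^{-1}v_t-v_{xx}-v^2$ for a suitably large $\chi\in C_c^\infty(I)$.
Iterate the claim with tolerances $4^{-j}\eps$. The resulting functions converge in $L^2$,
and the measures tend to zero. The limit has all the stated properties.
\end{proof}

\section{Loose ends}

\begin{proof}[Proof of Corollary~\ref{cor:cauchy}]
For \eqref{nls} this is immediate from Theorem~\ref{thm:rigid}, since Bourgain solutions
are continuous from $\R$ to $L^2$ and are determined by their value at one time. If
$u\in L^3_{\rm loc}$ solves \eqref{mod}, then $\|u(t)\|_2^2$ is locally integrable, and
\begin{equation}\label{phase}
\tilde u(t)=\exp\Big(2i\omega\int_{t_0}^t\|u(t')\|_2^2\,dt'\Big)u(t)
\end{equation}
solves \eqref{nls}. Thus $\tilde u$ is a Bourgain solution and the phase is linear in $t$.
The conclusion for \eqref{mod} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extended}]
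By \eqref{phase} it suffices to treat \eqref{nls}. Write
$u^\sharp(n)=\sup_t|\widehat u(t,n)|$ and
$A(u)(n)=\sum_{j-k+l=n}u^\sharp(j)u^\sharp(k)u^\sharp(l)$. Let $n_1,n_2,\dots$ list each integer
infinitely often. We construct trigonometric polynomials $u_\nu=u_{\nu-1}+w_\nu$ with
coefficients in $C_c^\infty(0,1)$, beginning with any $u_0\ne0$.

Let $c(t)$ be the $n_\nu$-th Fourier coefficient of $\cP(u_{\nu-1})$, and let
$B_\nu=\sup|c|$. If $B_\nu=0$ take $w_\nu=0$. Otherwise, for integers $q>2|n_\nu|$ and
$J\ge1$, put $D_a=\sum_{aJ\le m<(a+1)J}e^{iqmx}$ and
\[
w_\nu=\Big(\frac{B_\nu}{J(J+1)}\Big)^{1/3}
\Big(-\frac{\omega c(t)}{B_\nu}e^{in_\nu x}D_{10}+\chi(t)(D_{40}+D_{50})\Big),
\]
where $\chi\in C_c^\infty(0,1)$ takes values in $[0,1]$ and equals $1$ on the support of $c$.
The only terms of $\cN(w_\nu)$ with frequencies in $[-q/2,q/2]$ are the two containing
$D_{10}\overline{D_{50}}D_{40}$. This product has spectrum in $q\Z$ and mean $J(J+1)/2$.
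Hence the $n_\nu$-th coefficient of $\omega\cN(w_\nu)$ is $-c$. Moreover
$A(w_\nu)\lesssim B_\nu$ everywhere, and $A(w_\nu)$ vanishes on $[-q/2,q/2]\setminus\{n_\nu\}$.
Fix $q$ so large that $A(w_\nu)(n)\le2^{-\nu-1}\langle n\rangle$ for all $n\ne n_\nu$ and all $J$.

Now let $J\to\infty$. The $3J$ coefficients of $w_\nu$ and their time derivatives are
$O(J^{-2/3})$, and the frequencies are comparable to $J$. So $w_\nu\to0$ in each space
$C^0(\R,H^s\cap\cH^r)$ of the statement. The terms of $A(u_\nu)$ which involve both
$u_{\nu-1}$ and $w_\nu$ are $O(J^{-1/3})$, uniformly in $n$. Write
$e_\nu=\cP(u_\nu)^\sharp$. Taking $J$ large at each stage, we arrange that the spectra of
$u_0,w_1,w_2,\dots$ are disjoint, that $u_\nu$ converges in all these spaces to some
$u\ne0$, and that
\begin{align*}
e_\nu(n)&\le e_{\nu-1}(n)1_{n\ne n_\nu}+2^{-\nu}\langle n\rangle^2,\\
A(u_\nu)(n)&\le A(u_{\nu-1})(n)+CB_\nu1_{n=n_\nu}+2^{-\nu}\langle n\rangle.
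\end{align*}
Since $B_\nu=e_{\nu-1}(n_\nu)$, the first inequality implies that $e_\nu(n)\to0$ and that
$\sum_{\nu:n_\nu=n}B_\nu\lesssim\langle n\rangle^2$. The second then gives
$A(u)(n)\lesssim\langle n\rangle^2$. Thus the series defining the Fourier coefficients of
$\cN(u)$ converge absolutely and uniformly in $t$, with a polynomial bound in $n$, and
these coefficients satisfy the equation. By dominated convergence, $u$ is a solution in
the extended sense.
\end{proof}

\end{document}
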